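\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Main question}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Interpolation for normal bundles beyond the Brill--Noether range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $r\ge4$. We determine, with finitely many exceptions, the pairs $(d,g)$ for which some smooth nondegenerate curve of degree $d$ and genus $g$ in $\PP^r$ has a normal bundle satisfying interpolation. They are the pairs with $(r+1)d-(r-3)(g-1)\ge r^2+2r$, that is, with Brill--Noether number $\rho\ge-3g+3$. Interpolation was proved for $d\ge g+r$ by Atanasov, Larson and Yang, and for $\rho\ge0$ by Larson and Vogt.
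\end{abstract}

\tableofcontents

\section{Introduction}

One way to measure a family of projective curves is to count the general points that its members can be made to contain. The Hilbert scheme of curves of degree $d$ and genus $g$ in $\PP^r$ has expected dimension
\[\chi(d,g)=\chi(N_C)=(r+1)d-(r-3)(g-1),\]
and each point should impose $r-1$ conditions.

\begin{question}
For which $d$ and $g$ is there a smooth curve in $\PP^r$ whose deformations pass through as many general points as this count predicts?
\end{question}

The infinitesimal form of the question concerns the normal bundle. A vector bundle $E$ on a smooth curve \emph{satisfies interpolation} if $H^1(E)=0$ and, for a general effective divisor $D$ of each degree, one of $H^0(E(-D))$ and $H^1(E(-D))$ vanishes. If $N_C$ satisfies interpolation, then $H^1(N_C(-D))=0$ for general $D$ of degree at most $\chi(d,g)/(r-1)$. In that case $C$ can follow every small motion of the points of $D$.

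After work on rational curves \cite{Sa,Ra}, Atanasov, Larson and Yang \cite{ALY} proved interpolation for general nonspecial curves, with three exceptions. Larson and Vogt extended this to all curves of general moduli. Write $\rho=g-(r+1)(g-d+r)$.

\begin{theorem}[Larson--Vogt {\cite[Theorem 1.4]{LV}}]\label{LV}
In characteristic zero, if $\rho\ge0$, the normal bundle of a general Brill--Noether curve satisfies interpolation unless $(d,g,r)$ is one of $(5,2,3)$, $(6,4,3)$, $(6,2,4)$, $(7,2,5)$, $(10,6,5)$.
\end{theorem}

When $\rho<0$ there is no distinguished component of the Hilbert scheme, and earlier work has concentrated on the weaker condition $H^1(N_C)=0$; see \cite{Se,Pa,Lo,Ba}. For example, when $r\ge7$ Lopez \cite{Lo} obtains it for $\rho\ge-(2-\frac6{r+3})g+O_r(1)$. Pflueger \cite{Pf} reaches more negative $\rho$ with families of linear series of the expected dimension, without proving that they are very ample. Our main result gives the exact range in which interpolation occurs, up to finitely many cases in each dimension.

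\begin{theorem}\label{main}
Let $r\ge4$. For all but finitely many pairs $(d,g)$, there is a smooth connected nondegenerate curve $C\subset\PP^r_\CC$ of degree $d$ and genus $g$ whose normal bundle satisfies interpolation if and only if
\[(r+1)d-(r-3)(g-1)\ge r^2+2r.\]
\end{theorem}

The ranges of \cite{ALY}, of \cite{LV}, and of Theorem~\ref{main} are respectively
\[d\ge g+r,\qquad d\ge\frac{rg}{r+1}+r,\qquad d\ge\frac{(r-3)g+3}{r+1}+r.\]
Curves with $H^1(N_C)=0$ move in families of dimension $\chi(d,g)$, so we obtain an answer to the main question.

\begin{corollary}
Let $r\ge4$. For all but finitely many $(d,g)$, and every $n$, a smooth connected nondegenerate curve of degree $d$ and genus $g$ with $H^1(N_C)=0$ passes through $n$ general points of $\PP^r$ if and only if
\[\max\{(r-1)n,\ r^2+2r\}\le(r+1)d-(r-3)(g-1).\]
\end{corollary}

Some exceptions are unavoidable. For $r=4$, the pair $(6,3)$ satisfies the inequality of Theorem~\ref{main} but violates Castelnuovo's bound. Our proof does not list the exceptions. When equality holds in Theorem~\ref{main}, as it does infinitely often for even $r$, the curves have no deformations other than projective motions. Thus the theorem also contradicts the rigid curve conjecture \cite[1.47]{HM}.

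To prove the theorem, put $m=\chi(d,g)-r^2-2r=3g-3+\rho$. Attaching rational curves reduces us to bounded $m$. There we construct $C$ from a tropical curve made of a closed polygon, about $(r+1)d$ unbounded legs, and $g-1$ short chords. The slopes of the polygon have size comparable to $d$. The key point is that, measured against such a slope, the lattice is very fine. A chord can therefore have almost any prescribed direction while hardly disturbing the polygon, and each chord removes $r-3$ parameters. As $d\to\infty$ the rescaled polygon approximates a smooth loop, and interpolation becomes a problem about functions of one real variable.

The principle that a tropical curve with independent cycle conditions lifts to an algebraic curve is well known \cite{Mi,CFPU}. We need estimates uniform in $d$, and a variant for $m=0$, so we prove the lifting directly. The plumbing method we use is standard; compare \cite{GKN}.

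\subsection*{Summary}
Section~\ref{S:ind} contains the reduction to bounded $m$. In Section~\ref{S:loop} we choose the loop and solve the limiting interpolation problem. Section~\ref{S:poly} introduces polygons and chords. We place the chords in Section~\ref{S:clusters}, where the lattice is fine, and in Section~\ref{S:windows}, at the finitely many places where it is not. Section~\ref{S:curves} produces a smooth curve, and Section~\ref{S:base} proves that its normal bundle satisfies interpolation. The combinatorial construction of the polygon is deferred to Appendix~\ref{S:word}.

\subsection*{Conventions}
\begin{itemize}
\item We work over $\CC$, fix $r\ge4$, and write $\ii=\sqrt{-1}$. A pair $(d,g)$ is \emph{good} if a curve as in Theorem~\ref{main} exists.
\item $\Lambda=\ZZ^{r+1}/\ZZ\one$ is the cocharacter lattice of the torus of $\PP^r$, with generators $e_0,\dots,e_r$. Its dual is $\Lambda^*=\{\nu\in\ZZ^{r+1}:\sum\nu_i=0\}$. A \emph{root} is a vector $e_i^*-e_j^*$ with $i\ne j$.
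\item $V=\Lambda\otimes\RR$, and $|\cdot|$ denotes a fixed norm on $V$ or its dual norm. Tangent spaces of the torus are identified with $V_\CC$.
\end{itemize}

\section{The inductive argument}\label{S:ind}

In this section we deduce Theorem~\ref{main} from the following base cases.

\begin{proposition}\label{base}
For each $m\ge0$, all but finitely many pairs with $\chi(d,g)=r^2+2r+m$ are good.
\end{proposition}

The inductive step uses general modifications and a rational curve with perfectly balanced bundle, as in \cite{ALY,LV}. We recall two facts from \cite[\S\S1,3]{HH}, whose proofs hold for all $r$. For a nodal union $X\cup Y$, the bundle $N_{X\cup Y}|_X$ is obtained from $N_X$ by allowing a simple pole at each node in the direction of $Y$. If $H^1(N_{X\cup Y})=0$ and some section has a nonzero pole at every node, then $X\cup Y$ is smoothable.

\begin{lemma}\label{step}
If $(d,g)$ is good, then so is $(d+r-1,g+1)$.
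\end{lemma}
\begin{proof}
Let $C$ be a curve for $(d,g)$. Take general points $p,q\in C$ and a general line through each. These lines lie in a hyperplane $H$ transverse to $C$ at $p$ and $q$. Let $Y\subset H$ be a general rational normal curve tangent to them at $p$ and $q$. The stabilizer of the two flags in $\operatorname{Aut}H$ has orbits of dimension at least two off the two lines and $\overline{pq}$, so $Y\cap C=\{p,q\}$.

Suppose $E$ satisfies interpolation, and $E^+$ is obtained by allowing a pole at a general point in a general direction. If $H^1(E(-D))\ne0$, Serre duality shows that $E^+/E\to H^1(E(-D))$ is injective, so $H^0(E^+(-D))=H^0(E(-D))=0$. Hence $E^+$ satisfies interpolation. Applying this twice, $N_{C\cup Y}|_C$ satisfies interpolation.

The bundle $N_{C\cup Y}|_Y$ is an extension of $\Oc_Y(H)(p+q)\simeq\Oc_{\PP^1}(r+1)$ by $N_{Y/H}\simeq\Oc_{\PP^1}(r+1)^{r-2}$. So it is $\Oc_{\PP^1}(r+1)^{r-1}$. If $D'$ consists of $r$ general points of $Y$, it follows that
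\[H^i(N_{C\cup Y}(-D'-D))=H^i(N_{C\cup Y}|_C(-D))\]
for every divisor $D$ on $C\smallsetminus\{p,q\}$. Since $H^1(N_C)=0$, there are sections with arbitrary poles at $p$ and $q$. Thus $C\cup Y$ is smoothable, and we conclude by semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Proposition~\ref{base}]
Let $C$ be nondegenerate of genus $g\ge2$. A vector field on $\PP^r$ tangent to $C$ vanishes on $C$, and hence is zero. So $h^0(N_C)\ge r^2+2r$, and $H^1(N_C)=0$ forces $m\ge0$. Only finitely many pairs with $g\le1$ have $m<0$.

Conversely, by Theorem~\ref{LV} we may assume $0\le m<3g-3$. Lemma~\ref{step} increases $m$ by $b=r^2-r+2\ge14$. Write $m=kb+m_0$ with $0\le m_0<b$. Then $g-k>11g/14$. For large $g$, Proposition~\ref{base} shows that $(d-k(r-1),g-k)$ is good, and therefore so is $(d,g)$.
\end{proof}

For the rest of the paper we fix $m$ and a sequence of pairs with this value of $m$ and $d\to\infty$. It suffices to find a good pair in every such sequence, so we may pass to subsequences. Put
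\[M=(r+1)d,\qquad K=(\log M)^2,\qquad B=r+\max(m,1).\]

\section{A limiting interpolation problem}\label{S:loop}

In this section we choose the data that do not depend on $d$. Fix $n_1$ with $(r-1)n_1\ge r^2+2r+m$, and times $0<t_1<\dots<t_{n_1}<1$.

Given points $y_a$ of the torus and vectors $w_a\in V_\CC$, let $G_n\subset V_\CC^n$ be spanned by $w_1,\dots,w_n$, each in its own factor, and by the values at $(y_1,\dots,y_n)$ of the vector fields on $\PP^r$. These values are spanned by the diagonal and the vectors $((y_{a,j}/y_{a,i})e_i)_a$.

\begin{lemma}\label{limit}
For $(x_a,\sigma_a)_a$ in a dense open subset of $(V\times V)^{n_1}$, there are a neighborhood $\Omega$ of $(x_a)$ and subspaces $U_n\subset(V^*)^n$, $0\le n\le n_1$, with the following properties.
\begin{enumerate}
\item Suppose $(\log|y_a|)_a\in D\Omega$ with $D\to\infty$, and $\CC w_a\to\CC\sigma_a$. Then eventually $\dim G_n=\min(rn,\,n+r^2+2r)$, and $G_n^\perp\to U_n\otimes\CC$.
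\item If $U_n\ne0$, the functional $\omega\mapsto\sum\omega_a\cdot x_a$ is nonzero on $U_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first check that the stated dimension is the generic one. For $n\le r+3$, take points and tangents of a rational normal curve. Its normal bundle is $\Oc_{\PP^1}(r+2)^{r-1}$, and $\mathfrak{sl}_{r+1}$ maps onto the sections with kernel $\mathfrak{sl}_2$. The general orbit of this $\mathfrak{sl}_2$ has dimension $3<r$, so one more general point with a general direction kills the kernel.

Choose generators of $G_n$ that are generically a basis. Their wedge product is a finite sum $\sum y^\alpha P_\alpha(w)$ of Laurent monomials with nonzero polynomial coefficients. On a dense open set the numbers $\alpha\cdot x$ are distinct and the $P_\alpha(\sigma)$ are nonzero. The term with largest $\alpha\cdot x$ then dominates, which proves (1). Since $U_n$ is locally constant in $x$, shrinking the open set gives (2).
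\end{proof}

By (1), the $U_n$ annihilate the diagonal and $U_n\subset U_{n+1}$.

We now choose a trigonometric polynomial $x\colon\RR/\ZZ\to V$, with derivative $\sigma$, such that Lemma~\ref{limit} applies to $(x(t_a),\sigma(t_a))$ and the following hold.
\begin{enumerate}
\item[(L1)] Each $\sigma_i-\sigma_j$ with $i\ne j$ has exactly two zeros.
\item[(L2)] The projection of $x$ to $\RR^3/\RR\one$ given by any three coordinates is an embedding.
\item[(L3)] For $0\ne\nu\in\Lambda^*$, the zeros of $\nu\cdot\sigma$ are simple. At each zero $t$ there are $c,\kappa>0$ with $|\nu'\cdot\sigma(t)|\ge c|\nu'|^{-\kappa}$ for all $\nu'\in\Lambda^*\smallsetminus\RR\nu$.
\item[(L4)] The values of $\sigma$ span $V$. They avoid a finite collection of two-dimensional subspaces, depending only on $r$, which is specified in Lemma~\ref{standard}.
\end{enumerate}
To do this, start from $x_i(t)=\cos2\pi(t-\frac i{r+1})$, for which (L1) and (L2) hold stably. Perturb it within the trigonometric polynomials of a large fixed degree. Almost every perturbation satisfies (L3) and (L4). Indeed, a double zero, or a value in a given two-dimensional subspace, has codimension at least two at each time. At a simple zero $t$, the vector $\sigma(t)\in\nu^\perp$ depends submersively on the coefficients, and almost every vector of $\nu^\perp$ satisfies the Diophantine inequality. Finally, we rescale $x$ so that $|\sigma'|$ is as small as Appendix~\ref{S:word} requires.

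Given $B$ points of $\RR/\ZZ$, we identify $\theta\in\RR^B$ with a function that is constant on the arcs between them.

\begin{lemma}\label{breaks}
There are $B$ points of $\RR/\ZZ$, called the \emph{break times}, such that for every $0\le n\le n_1$ the map
\[\RR^B\to V\oplus U_n^*,\qquad\theta\mapsto\Big(\int_0^1\theta\sigma,\ \Big(\int_0^{t_a}\theta\sigma\Big)_{a\le n}\Big)\]
has maximal rank. Each break time can be taken to be a zero of $\nu\cdot\sigma$ for a nonzero $\nu\in\Lambda^*$ supported on three indices.
\end{lemma}
\begin{proof}
To $(\mu,\omega)\in V^*\oplus U_n$ associate the function
\[\Phi(t)=\int_0^t\Big(\mu+\sum_{t_a>\tau}\omega_a\Big)\cdot\sigma(\tau)\,d\tau\qquad(0\le t\le1).\]
The analytic function $\sigma$ spans $V$ on every interval. So we have identified the $V^*\oplus U_n$ with a nested sequence of spaces of functions. If the break times are $0,\tau_1,\dots,\tau_{B-1}$, the transpose of our map is evaluation at $\tau_1,\dots,\tau_{B-1}$ and $1$.

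Choose $\tau_1,\dots,\tau_r$ to impose independent conditions on the space with $n=0$. By Lemma~\ref{limit}(2), $\Phi(1)=\sum\omega_a\cdot x(t_a)$ imposes one more condition on each larger space. Choose each further point so that it imposes a new condition on the smallest space in which a nonzero function survives. This gives maximal rank for all $n$.

Maximal rank is an open condition, and the nonconstant function $(\sigma_0-\sigma_1)/(\sigma_0-\sigma_2)$ takes rational values on a dense set. This gives the last statement.
\end{proof}

\section{Polygons and chords}\label{S:poly}

In this section we set up the tropical objects. They depend on a small constant $\epsilon$ and on $R$, a sufficiently large constant multiple of $\epsilon^{-2}$. Constants in $O(\epsilon)$ and $O(1/R)$ depend only on the data of Section~\ref{S:loop}. Otherwise, ``bounded'' means bounded independently of $d$, and $d$ is always taken large last.

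\subsection{The polygon}
A \emph{polygon} is a cyclic sequence of \emph{sides}, with slopes $s_k\in\Lambda$, separated by \emph{legs}. Each leg has a type $i_k\in\{0,\dots,r\}$ and weight $1$ or $2$, and $s_k-s_{k-1}$ is its weight times $e_{i_k}$. A \emph{block} is a string of $r$ consecutive sides together with the $r-1$ legs between them.

A \emph{resonance} is a pair $(\nu,t)$ with $\nu\in\Lambda^*$ primitive, $|\nu|\le R$, $\nu\cdot\sigma(t)=0$ and $\nu\cdot\sigma'(t)<0$. By (L3) there are finitely many, at distinct times. For small $\epsilon$ these include the break times. By (L1), exactly $r(r+1)$ resonances have $\nu$ a root.

\begin{proposition}\label{word}
There is $c_0>0$, independent of $R$, such that for large $d$ there is a polygon with the following properties.
\begin{enumerate}
\item[(W1)] The legs of each type have total weight $d$, and $s_k=M\sigma(k/M)+o(M)$.
\item[(W2)] The legs of any block have distinct types. The two missing types $a,b$ satisfy $|s_{k,a}-s_{k,b}|\ge c_0M$ on the block.
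\item[(W3)] Each resonance $(\nu,t)$ has a \emph{central side}, of index $Mt+o(M)$ and slope $M\sigma(t)+O(1)$. Within distance $\sqrt M$ of it, the types have period $r-1$, and the integers $n_k=\nu\cdot s_k$ satisfy $n_{k+r-1}<n_k$ and have no two consecutive zeros. They equal $1$ on the central side and are negative on one of the next two. At root resonances and at break times they are nonincreasing.
\item[(W4)] Outside a bounded distance from the central sides, $|\nu\cdot s_k|\ge R$ for all $\nu\in\Lambda^*$ with $0<|\nu|\le R$.
\item[(W5)] The legs of weight $2$ are those immediately following the central sides of the root resonances.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{S:word}. The number of sides is
\begin{equation}\label{sides}
(r+1)d-r(r+1)=(r-3)(g-1)+r+m.
\end{equation}

Define the \emph{local norm} at side $k$ by $\|v\|_k=\inf_{a\in\RR}(|a|+|v-as_k|)$. By (W2), $s_k$ and the vectors $e_i$ of the legs of a block containing side $k$ form a basis of $V$. We call the resulting coordinates \emph{local coordinates}. The local norm is comparable to their maximum, with constants independent of $R$ and $d$. The same is true for the basis formed by the $r$ slopes of the block. Local norms at bounded distance from each other are comparable.

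\begin{lemma}\label{lattice}
At a side as in (W4), every vector of $V$ is within $O(1/R)$ of $\Lambda$ in the local norm. There is $\delta\in(0,1)$ such that, at the central side of any resonance $(\nu,t)$, every vector of $\nu^\perp$ is within $O(M^{-2\delta})$ of $\Lambda\cap\nu^\perp$.
\end{lemma}
\begin{proof}
By the transference theorem \cite[Chapter XI]{Ca}, the covering radius of a lattice times the least norm of a nonzero dual vector is bounded in terms of the dimension. The dual of the local norm is $\max(|\nu'|,|\nu'\cdot s_k|)$, which gives the first statement.

At a central side, (L3) gives $|\nu'\cdot s_k|\ge cM|\nu'|^{-\kappa}-O(|\nu'|)$ for $\nu'\notin\RR\nu$. If $2\delta(\kappa+1)<1$, all such $\nu'$ have dual norm at least $M^{2\delta}$. Since $\nu$ has bounded dual norm, nonzero vectors of $\Lambda^*/\ZZ\nu$ have quotient norm at least $M^{2\delta}-O(1)$.
\end{proof}

\subsection{Frameworks}
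A \emph{framework} consists of positive lengths for the sides and a set of \emph{chords}. Chord $j$ has two ends $p_j<q_j$ on the polygon, a bounded number of sides apart. It also has a \emph{direction} $u_j\in V$, a \emph{tension} $\gamma_j\ge0$, and a number $y_j>0$. Its \emph{slope} is $c_j=\gamma_ju_j$.

The feet of the legs and the ends of the chords are the \emph{vertices}. They cut the polygon into \emph{segments}. A segment on side $k$ has slope $S=s_k-\sum c_j$, where the sum is over the chords spanning it. With the directions and tensions fixed, we regard the lengths and the $y_j$ as a vector $\xi$ of \emph{variables}, and consider the linear equations
\begin{equation}\label{eqs}
L_j\xi:=\int_{p_j}^{q_j}S-y_ju_j=0,\qquad L_\infty\xi:=M^{-2}\oint S=0.
\end{equation}
We measure $L_j$ in the local norm at $p_j$, and $L_\infty$ in the fixed norm.

A solution has a \emph{picture} in $V$. The segments have velocity $S$, the chords are straight, and a leg of type $i$ is a ray with direction $-e_i$. If all $c_j$ are nonzero lattice vectors, the picture is a balanced tropical curve in which chord $j$ has length $y_j/\gamma_j$.

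Choose a side $k$ for each $d$, with $k/M\to t$, and draw the nearby part of the picture in local coordinates. A limit of these drawings, with their lengths and directions, is a \emph{local limit}. It lies in $\RR\oplus V/\RR\sigma(t)$, where $s_k$ becomes $(1,0)$ and $e_i$ becomes $(0,e_i)$.

\begin{definition}
Let $W_v$ be the span of the directions at a vertex $v$. A local limit is \emph{clean} if:
\begin{enumerate}
\item[(C1)] the picture is injective;
\item[(C2)] $\dim W_v$ is one less than the valence of $v$, and $W_v\cap W_{v'}$ is a line whenever $v$ and $v'$ are adjacent;
\item[(C3)] the two segments at each vertex have different lengths.
\end{enumerate}
\end{definition}

\section{Chords away from the resonances}\label{S:clusters}

In this section we place all but boundedly many of the chords.

Around each central side we set aside a \emph{window} of bounded length. It contains the sides excluded in (W4), and at least $1/\epsilon$ more in each direction. Each stretch between consecutive windows is covered by a \emph{cluster}: a sequence of blocks whose first sides form an arithmetic progression of difference $r-3$. Each block will carry one chord, from its first side to its last. A cluster begins and ends at its outermost chord ends.

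Each cluster determines a residue class modulo $r-3$. We choose these classes to be equal across each window, with two kinds of exception:
\begin{itemize}
\item The class increases by one across each of the $B$ windows at the break times. These \emph{break windows} divide the polygon into $B$ \emph{arcs}.
\item If $m=0$, the class decreases by one across one other window, belonging to a root. We call this window \emph{pinned}.
\end{itemize}
By \eqref{sides}, these requirements are consistent around the polygon.

In the \emph{standard} framework on a cluster, leg $k$ is at position $k+(-1)^k\eta$. Each chord runs from $2/7$ before the first leg of its block to $1/7$ after the last. It has tension zero, $y_j=q_j-p_j$, and $u_j$ is determined by $L_j=0$.

\begin{lemma}\label{standard}
For a suitable small $\eta>0$, and small $\epsilon$, the following holds. If a framework on a cluster satisfies the chord equations, and its variables, directions and tensions are within $O(\epsilon)$ of the standard ones, then its local limits are clean.
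\end{lemma}
\begin{proof}
Consider first the standard framework with $\eta=0$. Write the polygon as $(\tau,X(\tau))$. The chord over $I=[p,q]$ is $(\tau,X(\tau)+\sum_kG_I(\tau,k)e_{i_k})$, where
\[G_I(\tau,k)=\frac{(\min(\tau,k)-p)(q-\max(\tau,k))}{q-p}\quad\text{for }k\in I,\]
and $G_I=0$ otherwise. For $p<\tau<q$ there are $r-1$ positive coefficients, and the corresponding $e_i$ are independent modulo $\sigma(t)$. So the open chord misses the polygon and the legs.

Let $I'=[p',q']$ be another chord with $p<p'<q$. We claim that
\[v(\tau)=\sum_k(G_I-G_{I'})(\tau,k)\,e_{i_k}\]
is nonzero in $V$ for $\tau\in[p',q]$. Suppose it is a multiple of $\one$ in $\RR^{r+1}$. A type missing from $I$ has coefficient at most $0$, and a type missing from $I'$ has coefficient at least $0$, so the multiple is zero. The type of a shared leg occurs only once in $I\cup I'$, so $G_I-G_{I'}$ vanishes at each shared leg. As a function of $k\in[p',q]$, this difference is affine and not identically zero. Hence only one leg is shared, which forces $r=4$. The remaining coefficients can then cancel only if $(q-\tau)\{2,9\}=(\tau-p')\{1,8\}$, which is impossible. As $v$ is affine in $\tau$, its values lie in a two-dimensional subspace. We include this subspace in (L4), and (C1) follows.

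At a vertex on a side of slope $s$, the plane $W_v$ is spanned by $s$ and a vector $b_v$. At a leg, $b_v=e_i$. At a chord end, $b_v$ has two zero coordinates, and the others are $1,8,15,\dots$ or $2,9,16,\dots$ in some order, according to the end. The vectors at the two ends of a segment are therefore independent in $V$, and we include their span in (L4). This gives (C2) for segments. For a chord, (C2) holds because $u_j$ involves all $r$ slopes of its block. We have used only finitely many subspaces, depending only on $r$.

Conditions (C1) and (C2) are open and involve only boundedly many sides at a time. The possible standard local limits form a compact family. So (C1) and (C2) persist for small $\eta>0$, when (C3) also holds. All three then persist for small $\epsilon$.
\end{proof}

\begin{lemma}\label{cluster}
Each cluster carries a solution $\xi^0$ of the chord equations, within $O(\epsilon)$ of the standard framework, with $\gamma_j=\epsilon$ and $c_j\in\Lambda$. For these slopes, the values $L_j\xi$ and any one variable can be prescribed arbitrarily. They determine $\xi$, and the coordinatewise ratio $\xi/\xi^0$ has oscillation $O(\sum_j\|L_j\xi\|)$.
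\end{lemma}
\begin{proof}
Block $j$ has $r+1$ variables: the lengths of its $r-2$ inner sides, the distances from the chord ends to its outer legs, and $y_j$. Consecutive blocks share exactly one of these. We have
\begin{equation}\label{perturb}
L_j=L_j^0-\epsilon\sum_{|j'-j|\le2}\operatorname{length}\big([p_j,q_j]\cap[p_{j'},q_{j'}]\big)\,u_{j'},
\end{equation}
where $L_j^0$ is the expression without tensions. Each overlap is linear in the variables of blocks $j$ and $j'$. When $u_j$ is nearly standard, its coordinates in the basis of slopes of the block are bounded away from zero. So $L_j^0$ and any one variable of the block determine the other $r$, with uniform bounds.

We add the blocks one at a time. Suppose the first $J-1$ equations have been solved. Give the new variables their standard values, and let $\bar u$ be the direction for which $L_J^0=0$. By Lemma~\ref{lattice}, choose $c_J=\epsilon u_J\in\Lambda$ with $\|u_J-\bar u\|\le\epsilon$. Now all $J$ equations hold, except for errors $O(\epsilon)$ in the last three.

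We seek a correction $\zeta$ that vanishes on the first inner side of the cluster. Let $a_j$ be the maximum of $|\zeta|$ on block $j$, and $a_0=0$. By \eqref{perturb}, for a uniform constant $A\ge1$,
\[a_j\le Aa_{j-1}+A\|L_j\zeta\|+A\epsilon\max_{|j'-j|\le2}a_{j'}.\]
Multiply by $(2A)^{J-j}$ and take the maximum over $j$. For small $\epsilon$, the first and last terms on the right are absorbed by the left side. So the square system for $\zeta$ is invertible, and $a_j=O(\epsilon(2A)^{j-J})$. These corrections are summable in $J$, so every variable stays within $O(\epsilon)$ of its standard value. This constructs $\xi^0$.

For arbitrary $\xi$, let $o_j$ be the oscillation of $\xi/\xi^0$ on block $j$. Subtract from $\xi$ the multiple of $\xi^0$ that agrees with it at one variable of this block. Then \eqref{perturb} gives
\[o_j\le A'\|L_j\xi\|+A'\epsilon\sum_{|j'-j|\le2}o_{j'}\]
for a uniform $A'$. Summing over $j$ proves the estimate. Unique solvability follows because the system is square.
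\end{proof}

We call the value of $\xi/\xi^0$ at one chosen variable the \emph{scale} of the cluster. The clusters of the arc from $\tau$ to $\tau'$ contribute $x(\tau')-x(\tau)+O(\epsilon)$ to $L_\infty$. The vectors $x(\tau')-x(\tau)$ sum to zero, and they span $V$ by Lemma~\ref{breaks} with $n=0$. We can therefore multiply $\xi^0$ on each arc by a factor $1+O(\epsilon)$ so that the total contribution of the clusters to $L_\infty$ is exactly zero. We do so.

\section{Chords at the resonances}\label{S:windows}

We now fill in the window of a resonance $(\nu,t)$. Call $\nu\cdot v$ the \emph{height} of $v$, and call $v$ \emph{horizontal} if its height is zero. Lemma~\ref{lattice} lets us approximate only horizontal directions here, so all new chords must be horizontal.

In the pinned window, one chord will end exactly at the foot of a leg. Let $i$ be the type of this leg, and $S$ the slope of the segment just before it. For this \emph{pinned chord} we introduce two more variables $\alpha,\beta$, and add $\alpha S+\beta e_i$ to its equation. Their values in $\xi^0$ will be
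\begin{equation}\label{ab}
\alpha=0,\qquad\beta=(\log\sqrt2)/K.
\end{equation}

\begin{proposition}\label{window}
After passing to a subsequence, $\xi^0$ extends over each window to a solution of the chord equations, using boundedly many horizontal chords of tension zero. The local limit at the window exists and is clean.

On the window and its two adjacent clusters, one can prescribe arbitrarily the values $L_j\xi$ and the scale of either cluster; for a break window, one prescribes the scales of both. These data determine $\xi$, and $\max|\xi|$ is at most a bounded multiple of the sum of their norms.
\end{proposition}
\begin{proof}
Pass to a subsequence along which the types and the $n_k$ near the window are constant and the adjacent clusters converge. We work in the limit until Step 4. By (W4), the height increases strictly along the left cluster, and decreases strictly to $-\infty$ along the right cluster. The segments and vertices present before we add chords are called \emph{old}.

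\emph{Step 1: the chords.} The \emph{seed} is a block in the residue class of the right cluster that contains the central side and the next two. The $n_k$ take both signs on it, and the first exceeds the last. So the first is positive or the last is negative. In a break or pinned window both are true, by monotonicity. In any other window the two clusters have the same class, and we may reverse the orientation. We can thus assume that the first side $E$ of the seed has $n_k>0$.

The \emph{seed chord} joins $E$ to the last side of the seed. Every other new chord has an \emph{outer} end and an \emph{inner} end, at the same height. These chords form two fans.
\begin{itemize}
\item The outer ends of the \emph{right fan} lie on every $(r-3)$rd old segment to the right of the last side of the seed. The last one lies on the second segment of the right cluster. The inner ends lie on $E$.
\item The outer ends of the \emph{left fan} lie on every $(r-3)$rd old segment to the left of $E$. The last one lies on the second segment of the left cluster, counted from the window; in a break window it lies on the first. The inner ends lie in the right cluster.
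\end{itemize}
In the pinned window, the first step of the left fan is $r-4$ instead of $r-3$, and this first chord is the pinned chord. Its inner end is a leg of the right cluster whose type $i$ is not among the $r-4$ types just passed. Our choice of residue classes makes the fans end where stated.

We choose the lengths outside the seed chord first, treating $E$ for now as a full line. Choose the free lengths and the outer ends on the right; these determine the inner ends on $E$. Then make $E$ extend far to the left, and choose the free lengths and outer ends on the left. These outer ends are low enough to have inner ends in the right cluster. The pinned chord is made horizontal by adjusting the distance along $E$.

No two consecutive sides are horizontal. So the heights of the fan chords, other than the pinned one, can be varied independently. For a general choice, the new chords have distinct heights, their ends avoid all other vertices (except for the pinned end), and (C3) holds outside the seed.

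Give the $r$ pieces of sides spanned by the seed chord the lengths $D\ell_k$. Here $D$ is large, and the $\ell_k>0$ are general subject to $\sum\ell_kn_k=0$. Then $u=\sum\ell_ks_k$ is a general vector in an open subset of $\nu^\perp$. Put $y_j=1$ for each new chord. Its direction is
\[u_j=Du+v_j,\]
where $v_j$ is independent of $D$ and $\ell$. We choose $u$ first and then $D$. In particular, we can make all the $u_j$ avoid any finite collection of fixed subspaces not containing $\nu^\perp$.

\emph{Step 2: the equations.} We use the following observation.
\begin{itemize}
\item[$(*)$] Take local coordinates at a side lying before all the legs of the seed, and a slope $S$ lying after them, or vice versa. Up to a common sign and factors $1+O(\epsilon)$, the last $r-1$ coordinates of $S$ are the total weights of the intervening legs of each type. These weights are positive and differ by at most $2$.
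\end{itemize}

The seed equation determines the $r+1$ variables of the seed from any one of them. We then take the right fan, followed by the left fan, each from the seed outward. Each chord brings $r$ new variables: the lengths of the $r-3$ old segments that it is the first to span completely, the positions of its two ends, and $y_j$. The length of the outermost segment of a cluster serves here as its scale, and determines the rest of the cluster by Lemma~\ref{cluster}.

The coefficients of the new variables are, up to sign, $r-2$ consecutive old slopes near the outer end, the slope at the inner end, and $u_j$. We claim that they form a basis. If no cluster segment is among the $r-2$, then these slopes span the same space as one side slope $s$ and $r-3$ of the $e_i$. By $(*)$, the inner slope lies outside this space.

Otherwise, let $u'$ be the direction of the outermost chord of the cluster, and let $s$ be the slope of the side carrying its outermost end. The $r-2$ slopes are again independent, and they lie in the span of $s$, $u'$ and $r-3$ of the $e_i$. The two remaining coordinates of $u'$ are nonzero, with ratio bounded away from $1$ independently of $\epsilon$. Those of the inner slope have ratio $1+O(\epsilon)$, by $(*)$ and the length of the window. So the inner slope is again independent of the others.

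In both cases we have a hyperplane, and it differs from $\nu^\perp$ because the inner slope is not horizontal. Hence $u_j$ completes a basis. For the pinned chord, $\alpha$ and $\beta$ replace one length and the position of the inner end. The coefficients are then $r-3$ consecutive side slopes, including that of $E$, together with $e_i$, $S$ and $u_j$. They form a basis for the same reason.

The system is thus block triangular. It determines the scales of both clusters from the seed, except that in a break window the left scale does not occur. With zero right-hand sides, the part it determines is a multiple of $\xi^0$. So we may prescribe the scale of a cluster in that part in place of the seed variable.

\emph{Step 3: cleanness.} The new chords lie at different heights, so they are disjoint. Near each end of a new chord, the part of the old picture that it could meet consists of finitely many fixed segments and rays. The directions from this end that hit one of them lie in finitely many planes. Since $\dim\nu^\perp\ge3$, the vector $u$ avoids these planes. On the scale $D$, the picture tends to that of the seed chord alone, which misses the polygon and legs as in Lemma~\ref{standard}. This proves (C1) for large $D$. Condition (C3) holds in the seed because $\ell$ is general.

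Step 2 gives (C2) along the new chords. For a segment joining a new end to an old vertex, (C2) says that $u_j$ avoids a fixed plane, or at the pinned vertex a fixed nonhorizontal three-dimensional space. This holds for general $u$.

Finally, suppose that ends of two new chords $j,j'$ bound a segment of slope $S$. This segment lies on $E$ or in the right cluster, so it is not horizontal. Modulo $S$ and up to sign, $v_j-v_{j'}$ is the displacement between the opposite ends, which is a positive combination of slopes from the other side of the seed. By $(*)$, it is not in the span of $S$ and any one $e_i$. Taking $u$ outside the span of $S$, $e_i$ and $v_j-v_{j'}$ gives (C2).

\emph{Step 4: finite $d$.} Use the same lengths, and give $\alpha,\beta$ the values \eqref{ab}. Move the inner ends by $o(1)$ to make the chords exactly horizontal; for the pinned chord, adjust the distance along $E$ instead. The finitely many matrices of Step 2 converge to invertible ones. Together with Lemma~\ref{cluster}, this gives the stated bound.
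\end{proof}

We now assemble the whole framework. The chord equations can be solved uniquely and boundedly with arbitrary right-hand sides and one prescribed scale in each arc. The homogeneous solution $\xi_\theta$ with scales $\theta\in\RR^B$ equals $\theta\xi^0$ on the clusters. Hence
\begin{equation}\label{flex}
L_\infty\xi_\theta=\int_0^1\theta\sigma+O(\epsilon|\theta|),
\end{equation}
and the same holds for the part of $L_\infty$ between any two times.

Choose $r$ arcs whose displacements form a basis of $V$. Let $\Lc\xi$ consist of the $L_j\xi$, of $L_\infty\xi$, and of the scales of the other $B-r$ arcs. Use the maximum norm on variables, and the sum of the norms on values. By \eqref{flex}, $\Lc$ has a bounded inverse. Also $L_\infty\xi^0=O(1/M)$, because only the windows contribute.

Finally, give every window chord tension $M^{-\delta}$. By Lemma~\ref{lattice}, we can change its direction by $O(M^{-\delta})$ so that its slope lies in $\Lambda$. If $m=0$, and $c$ is the slope of the pinned chord, we also add the term $-\alpha c$ to each integral in \eqref{eqs} whose path passes through or ends at the pinned vertex. These changes affect boundedly many equations, each by $O(M^{-\delta})$.

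\begin{corollary}\label{final}
The resulting framework has integral slopes and $g-1$ chords. The operator $\Lc$ has a bounded inverse, and \eqref{eqs} has a solution $\xi^1=\xi^0+O(M^{-\delta})$, all of whose local limits are clean.
\end{corollary}
\begin{proof}
Only the number $J$ of chords remains to be checked. By \eqref{sides}, there are $(r-3)(g-1)+B+3J$ variables. The $rJ$ scalar chord equations are independent and have a $B$-dimensional space of solutions. So $J=g-1$.
\end{proof}

\section{From frameworks to smooth curves}\label{S:curves}

In this section we lift the framework to an embedded curve. Let $\Gamma$ be its graph, which has genus $g$. We call a quantity \emph{negligible} if it is $O(M^{-A})$ for every $A$; an example is $e^{-cK}$ with $c>0$.

\subsection{Plumbing}
To each vertex $v$ attach a sphere with one special point for each half-edge $e$ at $v$. Let $w_e\in\Lambda$ be the outgoing slope of $e$; for a leg of type $i$, it is $-e_i$ times the weight. Put $\Phi_v(z)=-\sum w_e\log(z-z(e))$, summed over the finite special points $z(e)$. In a coordinate $z_e$ centered at a special point,
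\[\Phi_v=-w_e\log z_e+\kappa_e+\psi_e(z_e),\qquad\psi_e(0)=0.\]
At a trivalent vertex we use the points $0,1,\infty$ and the coordinates $z,1-z,1/z$. Then $\kappa_e\in\pi\ii\Lambda$.

At the pinned vertex we put the incoming segment at $0$, the leg at $1$, the outgoing segment at $\infty$, and the chord at a point $\lambda$ near $\ii$, with coordinate $z-\lambda$. Thus $\Phi_v=S\log z+e_i\log(z-1)+c\log(z-\lambda)$. Modulo $\pi\ii\Lambda$, the constants $\kappa_e$ at $0,\infty,\lambda$ are $\alpha c$, $0$ and $\alpha S+\beta e_i$, where
\begin{equation}\label{lambda}
e^\alpha=\lambda,\qquad e^\beta=1-\lambda.
\end{equation}

Now let $\xi$ be a complex vector of variables. It gives each bounded edge a complex length $Z_e$, which is $y_j/\gamma_j$ for a chord. Assume that the numbers $q_e=e^{-Z_e}$ are negligible. Remove the discs $|z_e|\le4|q_e|$. Glue the annuli $4|q_e|<|z_e|<1/4$ by $z_ez_{\bar e}=q_e$, where $\bar e$ is the opposite half-edge. This gives a compact Riemann surface $C$ of genus $g$.

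On the discs $|z_e|\le1/4$, for $e$ bounded, consider the equations
\[g_e=\psi_e+\sum_{e'\ne e}h_{e'},\qquad h_e(z_e)=g_{\bar e}(q_e/z_e)-g_{\bar e}(0),\]
where $e'$ runs over the bounded half-edges at the same vertex. By the Schwarz lemma, this is a fixed point problem for an operator of norm $O(\max|q_e|)$. It has a unique solution, holomorphic in the parameters, and $g_e-\psi_e$ is negligible. Put $F_v=\Phi_v+\sum h_e$. On the neck from $v$ to $v'$, the difference $F_v-F_{v'}$ is the constant
\[\Delta_e=w_eZ_e+\kappa_e-\kappa_{\bar e}+g_e(0)-g_{\bar e}(0).\]

Call the sums of the $\Delta_e$ around cycles of $\Gamma$ the \emph{periods}. If they lie in $2\pi\ii\Lambda$, then after adding constants the $F_v$ glue to a function $F$, well defined modulo $2\pi\ii\Lambda$. By (W1), $f=\exp F$ extends to a map $C\to\PP^r$ of degree $d$.

The polygon and the chord cycles form a basis of $H_1(\Gamma,\ZZ)$. Their periods are $M^2L_\infty\xi$ and the $L_j\xi$, up to constants in $\pi\ii\Lambda$ and negligible terms. So we must solve
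\begin{equation}\label{period}
L\xi+\operatorname{Err}(\xi,\lambda)=\ii b,
\end{equation}
together with \eqref{lambda} when $m=0$. Here $L=(L_j,L_\infty)$, the function $\operatorname{Err}$ is holomorphic and negligible, and $b$ is real. Each $b_j$ may be changed by an element of $2\pi\Lambda$.

\begin{proposition}\label{solve}
There is a solution whose lengths satisfy $\Re\xi=K(\xi^1+o(1))$, and at which the period map is a submersion. If $m\ge1$, it lies in an $m$-dimensional family of solutions, whose tangent space differs negligibly from $\ker L$.
\end{proposition}
\begin{proof}
Let $\xi^2=\Lc^{-1}(b,0)$, which is real. We look for
\[\xi=\vartheta K\xi^1+\ii\xi^2+\zeta,\qquad\zeta=-\Lc^{-1}(\operatorname{Err}(\xi,\lambda),0),\]
where $|\vartheta-1|\le1/2$ and $\lambda$ is near $\ii$. For $\max|\zeta|\le2$, all $q_e$ are negligible. By Corollary~\ref{final} and Cauchy's estimates, the equation for $\zeta$ is a contraction on the unit ball. It has a negligible solution, holomorphic in $(\vartheta,\lambda)$. If $m\ge1$, take $\vartheta=1$. Varying the $m$ prescribed scales gives the required family.

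Let $m=0$. Consider the map $\nu^\perp\to\RR^2$ that places a vector in the equation of the pinned chord, applies $\Lc^{-1}$, and reads off $(\alpha,\beta)$. It is bounded in the local norm, and we claim that it is surjective for large $d$. Solve the window in the triangular order of Step 2 of Proposition~\ref{window}, starting from a zero seed. Then $\alpha,\beta$ are two of the coordinates of the given vector in the basis found there. They are independent on $\nu^\perp$, since another member of that basis, the slope of $E$, is not horizontal. Correcting $L_\infty$ and the prescribed scale adds a bounded multiple of $\xi^0$ on the window, which changes $(\alpha,\beta)$ by $O(1/K)$. The tensions of the window chords change it by $O(M^{-\delta})$. This proves the claim.

By Lemma~\ref{lattice}, we can therefore choose $b$ so that the $(\alpha,\beta)$-coordinates of $\xi^2$ are $(\pi/2,-\pi/4)+o(1)$. By \eqref{ab}, and since $KM^{-\delta}\to0$, we then have
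\[\alpha=\frac{\pi\ii}2+o(1),\qquad\beta=\vartheta\log\sqrt2-\frac{\pi\ii}4+o(1),\]
uniformly in $(\vartheta,\lambda)$. So the equations \eqref{lambda} converge to
\[\lambda=\ii,\qquad1-\lambda=(1-\ii)\,2^{(\vartheta-1)/2}.\]
This system has a nondegenerate solution at $(\vartheta,\lambda)=(1,\ii)$. Hence \eqref{lambda} has a nondegenerate solution at distance $o(1)$ from it.

In both cases the solution persists holomorphically under small complex changes of $b$. So the period map has a local section, and is a submersion.
\end{proof}

\subsection{The map is an embedding}

\begin{proposition}\label{embed}
For large $d$, the map $f$ is an embedding.
\end{proposition}
\begin{proof}
Suppose that, along a subsequence, $f(P)=f(Q)$ with $P\ne Q$. Each point of $C$ has a \emph{shadow} on $\Gamma$. This is the point at distance $-\log|z_e|$ along $e$ if some $|z_e|<1/4$, and otherwise the vertex of its sphere. Draw the picture with the lengths $\Re Z_e/K$. Differences of values of $\Re F/K$ agree with differences of pictures of shadows up to $o(M)$. For shadows a bounded number of sides apart, they agree up to $o(1)$ in the local norm.

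Choose three types different from those of any legs containing the two shadows, and project to these coordinates. This contracts those legs. The slopes of the polygon are $M(\sigma+O(\epsilon))$, so (L2) shows that the shadows lie in a short arc. On such an arc, some difference of the three coordinates has slope of constant sign and of size comparable to $M$. Hence the shadows are a bounded number of sides apart, and we may pass to a common local limit. By (L2), legs of different types are not parallel there. By (C1), the shadows either lie on the same leg or converge to the same point.

Put $a_e=\psi_e'(0)$. At a trivalent vertex, this is plus or minus one of the other slopes. At the pinned vertex it is, modulo $w_e$, a combination of two other slopes with coefficients of modulus comparable to $1$. Let $e$ join $v$ to $v'$. By (C2) and Cramer's rule, there is $\mu\in\Lambda^*$ with
\[\mu|_{W_v}=0,\qquad|\mu|\le M^{O(1)},\qquad|\mu\cdot a_{\bar e}|\ge c>0,\]
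where $c$ is independent of $d$. On the sphere of $v$, the function $\mu\cdot F$ is a constant plus $\sum_{e'}\mu\cdot h_{e'}$. If $q_{e'}/z_{e'}$ is negligible at $P$ and $Q$, then
\begin{equation}\label{diff}
h_{e'}(P)-h_{e'}(Q)=(a_{\bar e'}+\text{negligible})\,q_{e'}\Big(\frac1{z_{e'}(P)}-\frac1{z_{e'}(Q)}\Big).
\end{equation}

Suppose the shadows lie on the leg at $v$, or converge to $v$. Then $|z_{e'}|\ge|q_{e'}|^{o(1)}$ at $P$ and $Q$ for each bounded $e'$ at $v$. Let $e$ be the shortest edge at $v$. By (C3), and because chords are long, every other bounded edge at $v$ is longer by a factor bounded away from $1$. In terms of the spherical distance $\operatorname{dist}(P,Q)$, the contribution of $e$ to $\mu\cdot(F(P)-F(Q))$ is at least a constant times $|q_e|\operatorname{dist}(P,Q)$. Each other edge contributes at most $|q_{e'}|^{1-o(1)}\operatorname{dist}(P,Q)$. So $\mu\cdot(F(P)-F(Q))$ is nonzero and negligible. It cannot lie in $2\pi\ii\ZZ$, a contradiction.

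Suppose instead that the shadows converge to an interior point of a bounded edge $e$. Then $z_e$ and $z_{\bar e}$ are negligible at $P$ and $Q$, and
\[F=\text{constant}-w_e\log z_e+g_e(z_e)+g_{\bar e}(z_{\bar e}).\]
By symmetry, assume that $z_{\bar e}$ changes at least as much as $z_e$ between $P$ and $Q$. Then
\[\mu\cdot(F(P)-F(Q))=(\mu\cdot a_{\bar e}+\text{negligible})(z_{\bar e}(P)-z_{\bar e}(Q)),\]
which gives the same contradiction.

The same two estimates, with derivatives in place of differences, show that $df$ vanishes nowhere.
\end{proof}

\section{Base cases}\label{S:base}

We can now prove Proposition~\ref{base}, by showing that the curve $C\subset\PP^r$ just constructed has a normal bundle satisfying interpolation.

\begin{lemma}\label{h1}
We have $H^1(N_C)=0$.
\end{lemma}
\begin{proof}
The vector fields of the torus give a generically surjective map $V_\CC\otimes\Oc_C\to N_C$, which is surjective on $H^1$. The map $H^1(\Gamma,\CC)\to H^1(\Oc_C)$ is an isomorphism, because a holomorphic form with zero integral around every neck is zero. So $H^1(\Gamma,V_\CC)$ maps onto $H^1(N_C)$.

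Take any first-order variation of the plumbing parameters. The variation of each local map $\exp F_v$ is a section of $N_C$ over the corresponding piece of $C$. On each neck, these sections differ by the variation of $\Delta_e$. Thus the variation of the periods maps to zero in $H^1(N_C)$. By Proposition~\ref{solve}, every class in $H^1(\Gamma,V_\CC)$ is such a variation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{base}]
For each $a\le n_1$, choose a cluster segment on a side of index $Mt_a+o(M)$, and a point $P_a$ in the middle of its neck. After translating by an element of the torus,
\[\log|f(P_a)|=KM^2(x(t_a)+O(\epsilon)).\]
The tangent line at $P_a$ is spanned by the slope of the segment plus a negligible vector. This slope is a multiple $1+O(\epsilon)$ of the side slope, plus a bounded vector. So the tangent line tends to $\CC\sigma(t_a)$.

For small $\epsilon$, Lemma~\ref{limit} therefore applies. For every $n\le n_1$, the map
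\[\mathfrak{sl}_{r+1}\to\bigoplus_{a\le n}N_C|_{P_a}\]
has maximal rank, and its cokernel converges to $U_n^*\otimes\CC$.

If $m\ge1$, the family of Proposition~\ref{solve} gives a further map $\CC^m\to H^0(N_C)$. Up to $o(1)$, its tangent vectors are the $\xi_\theta$ with $L_\infty\xi_\theta=0$. Normalize $F$ at time $0$. By \eqref{flex} and its version for partial integrals, the corresponding section has value
\[M^2\Big(\int_0^{t_a}\theta\sigma+O(\epsilon|\theta|)\Big)\]
at $P_a$. In Lemma~\ref{breaks}, the first component of the map is surjective, so the second has maximal rank on its kernel. This persists under errors $O(\epsilon)$, because $\epsilon$ is chosen after the break times. Hence $\CC^m$ maps with maximal rank to the cokernel above.

For every $m\ge0$ we conclude that the composition
\[\mathfrak{sl}_{r+1}\oplus\CC^m\to H^0(N_C)\to\bigoplus_{a\le n}N_C|_{P_a}\]
has maximal rank for all $n\le n_1$. For $n=n_1$ it is injective; in particular $C$ is nondegenerate. By Lemma~\ref{h1}, $h^0(N_C)=r^2+2r+m$, so the first map is an isomorphism. Thus the second has maximal rank for every $n\le n_1$, and is injective for $n=n_1$. Together with $H^1(N_C)=0$, this is interpolation.
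\end{proof}

\appendix
\section{Construction of the polygon}\label{S:word}

In this appendix we prove Proposition~\ref{word}. A \emph{state} is a string of $r-1$ distinct types. Appending a type different from the last $r-2$, and dropping the first, gives a new state. The \emph{content} of a word is the vector in $\ZZ^{r+1}$ counting its letters.

\begin{lemma}\label{steer}
There is $u_0=u_0(r)$ with the following property. Fix a pair $\Pi$ of types, and call a state \emph{allowed} if its missing pair is not $\Pi$. Let $u\ge u_0$ and $v\in\{0,\pm e_0,\dots,\pm e_r\}$. Then any allowed state can be joined to any allowed state, through allowed states, by a word of content $u\one+v$.
\end{lemma}
\begin{proof}
Think of a state as $r-1$ slots, rewritten cyclically. At each step, the type in the current slot is either kept or exchanged with a missing type. While a type $b\notin\Pi$ stays missing, we can in this way permute the other $r$ types arbitrarily. We pass from $b$ to another $b'\notin\Pi$ through a state missing both. So there is a word joining the two given states that visits every allowed state.

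Into this word we can insert periodic words of three kinds:
\begin{itemize}
\item content $\one-e_b$, for $b\notin\Pi$;
\item content $\one-e_a-e_b$, for $a\in\Pi$ and $b\notin\Pi$;
\item content $\one$, using a cyclic order in which the members of $\Pi$ are not adjacent.
\end{itemize}
The images of the first two kinds generate $\Lambda$ as a group. Write $\Pi=\{a,a'\}$. Since at least three types lie outside $\Pi$, each generator occurs, up to an overall sign, in a relation
\[(e_a+e_b)+(e_{a'}+e_{b'})+\sum_{i\notin\{a,a',b,b'\}}e_i=0.\]
So they generate $\Lambda$ as a monoid. We can thus reach the content $v$ modulo $\one$, and then add any positive multiple of $\one$. There are only finitely many cases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{word}]
We first choose a missing pair $\{a,b\}$ for each resonance $(\nu,t)$. Let $\nu_{(1)}\ge\nu_{(2)}\ge\cdots$ be the entries of $\nu$. If $\nu$ is not a root, then $\nu_{(1)}+\nu_{(2)}\ge2$. If $\nu_{(1)}\ge4$, then also $\nu_{(1)}+\nu_{(3)}\ge2$, because $\nu_{(3)}\ge-2\nu_{(1)}/(r-1)$.

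If $\nu_{(1)}\le3$ or $t$ is a break time, let $a,b$ index the two largest entries. There are finitely many such resonances, independently of $R$, and $\sigma_a(t)\ne\sigma_b(t)$ at each by (L3). For any other resonance, choose whichever of the two pairs above has the larger $|\sigma_a(t)-\sigma_b(t)|$. No two of the functions $\sigma_i-\sigma_j$ with $i<j$ vanish together. So we can choose $c_0$, independently of $R$, such that at each time at most one pair has $|\sigma_i-\sigma_j|<4c_0$, and no chosen pair has this property at its resonance.

Order the $r-1$ types other than $a,b$ as follows: those with $\nu_i=0$, then those with $\nu_i<0$, then the rest. Choose $s\in\Lambda$ with $s=M\sigma(t)+O(1)$ and $\nu\cdot s=1$. Take it as the slope of the central side, placed just before the first negative type. Repeat the period $\lceil\sqrt M\rceil$ times in each direction.

If $\nu$ is a root, give weight $2$ to the leg after the central side. Then $n_k$ jumps from $1$ to $-1$ and never vanishes. Otherwise, $n_k$ drops by $\nu_a+\nu_b\ge2$ in each period, so it becomes negative within two steps of the central side. It repeats a value only across a type with $\nu_i=0$, where it is congruent to $1$ modulo $\nu_a+\nu_b$ and hence nonzero. If $\nu$ is supported on three indices, no type in the period has $\nu_i>0$. This gives (W3) and (W5), apart from the indices of the central sides.

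It remains to connect these stretches. From the last slope of the stretch at time $t$, go straight to $M\sigma(t+M^{-1/2})$. Follow $M\sigma$ until time $M^{-1/2}$ before the next resonance, and then go straight to the first slope of its stretch. By (L3), along this path $|\nu\cdot s|$ is at least a constant times $\sqrt M$ for all $\nu\in\Lambda^*$ with $0<|\nu|\le R$.

Approximate the path, within bounded distance, by a lattice path with steps $\pm e_i$. Realize each step by Lemma~\ref{steer}, forbidding the pair with $|\sigma_i-\sigma_j|<2c_0$ if there is one. Between steps, use states whose missing pair has $|\sigma_i-\sigma_j|\ge3c_0$. This gives (W2) and (W4).

Since $|\sigma'|$ is small in terms of $r$, a time interval of length $l$ uses at most $lM/2+O(\sqrt M)$ legs. We can therefore insert words of content $u\one$ so that time $t$ is reached at index $Mt+o(M)$. The slopes close up, so the total content, counted with weights, is a multiple of $\one$. As every $u\ge u_0$ is available, we can make it exactly $d\one$. This gives (W1) and completes (W3).
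\end{proof}

\begin{thebibliography}{99}
\bibitem{ALY} A.~Atanasov, E.~Larson, and D.~Yang, \emph{Interpolation for normal bundles of general curves}, Mem. Amer. Math. Soc. \textbf{257} (2019), no.~1234; arXiv:1509.01724.
\bibitem{Ba} E.~Ballico, \emph{Good components of curves in projective spaces outside the Brill--Noether range}, Turkish J. Math. \textbf{45} (2021), 423--444.
\bibitem{Ca} J.~W.~S.~Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
\bibitem{CFPU} M.-W.~Cheung, L.~Fantini, J.~Park, and M.~Ulirsch, \emph{Faithful realizability of tropical curves}, Int. Math. Res. Not. (2016), 4706--4727.
\bibitem{GKN} S.~Grushevsky, I.~Krichever, and C.~Norton, \emph{Real-normalized differentials: limits on stable curves}, Russian Math. Surveys \textbf{74} (2019), 265--324.
\bibitem{HM} J.~Harris and I.~Morrison, \emph{Moduli of curves}, Springer, 1998.
\bibitem{HH} R.~Hartshorne and A.~Hirschowitz, \emph{Smoothing algebraic space curves}, Algebraic geometry, Sitges 1983, Lecture Notes in Math. \textbf{1124}, Springer, 1985, 98--131.
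\bibitem{LV} E.~Larson and I.~Vogt, \emph{Interpolation for Brill--Noether curves}, Forum Math. Pi \textbf{11} (2023), e25; arXiv:2201.09445.
\bibitem{Lo} A.~F.~Lopez, \emph{On the existence of components of the Hilbert scheme with the expected number of moduli, II}, Comm. Algebra \textbf{27} (1999), 3485--3493.
\bibitem{Mi} G.~Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\RR^2$}, J. Amer. Math. Soc. \textbf{18} (2005), 313--377.
\bibitem{Pa} G.~Pareschi, \emph{Components of the Hilbert scheme of smooth space curves with the expected number of moduli}, Manuscripta Math. \textbf{63} (1989), 1--16.
\bibitem{Pf} N.~Pflueger, \emph{Linear series with $\rho<0$ via thrifty lego-building}, arXiv:2201.08869.
\bibitem{Ra} Z.~Ran, \emph{Normal bundles of rational curves in projective spaces}, Asian J. Math. \textbf{11} (2007), 567--608.
\bibitem{Sa} G.~Sacchiero, \emph{Normal bundles of rational curves in projective space}, Ann. Univ. Ferrara Sez. VII \textbf{26} (1980), 33--40.
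\bibitem{Se} E.~Sernesi, \emph{On the existence of certain families of curves}, Invent. Math. \textbf{75} (1984), 25--57.
\end{thebibliography}

\end{document}
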